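\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title[Scalar curvature at singularities of 4D Ricci flow]{Scalar curvature at
finite time singularities of four dimensional Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20}
\keywords{Ricci flow, scalar curvature, tangent flow}

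\begin{abstract}
Let $(M,g(t))$, $0\le t<T<\infty$, be a Ricci flow on a closed four-manifold.
With no assumption on the curvature, we show that a flat cone $\R^4/\Ga$,
$\Ga\ne\{1\}$, is never a tangent flow at time $T$. Consequently, if $T$ is a
singular time, then $\max R\ge c/(T-t)$ for all $t$ near $T$. Also, the flow
extends smoothly past $T$ whenever $R\in L^s_tL^p_x$ with $p>2$ and
$2/p+1/s\le1$. The rate and the range of exponents are optimal. The proof uses
an elliptic inequality for Ricci-flat trees due to OpenAI.
\end{abstract}
\maketitle

\section{Introduction}

Let $g(t)$, $t\in[0,T)$, $T<\infty$, be a smooth Ricci flow on a closed
four-manifold $M$. Simon \cite{Si} proved that if the scalar curvature $R$ is
bounded, then the flow converges to a $C^0$ Riemannian orbifold and can be
continued by the orbifold Ricci flow; see also Bamler and Zhang \cite{BZ}. A
recent preprint of OpenAI \cite{O2} shows that under the same hypothesis the flow
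extends smoothly on $M$. Thus $R$ is unbounded at a singular time. Here we
drop the hypothesis on $R$ and obtain the following results.

\medskip\noindent
(i) {\bf Flat cones are not tangent flows.}\\
No tangent flow at time $T$ is a flat cone $\R^4/\Ga$ with $\Ga\neq\{1\}$. Hence
every tangent flow at every singular point is a shrinking soliton with positive
scalar curvature (Theorem \ref{main}).

\medskip\noindent
(ii) {\bf The optimal blow-up rate for the scalar curvature.}\\
If $T$ is a singular time, then (Corollary \ref{rate})
\[
\liminf_{t\nearrow T}\,(T-t)^{1-2/p}\,\|R(\cdot,t)\|_{L^p(M,g(t))}>0
\qquad\text{for every }1\le p\le\infty .
\]
In particular $\liminf_{t\nearrow T}(T-t)\max_MR>0$. The round sphere shows that
the power of $T-t$ is optimal for each $p$.

\medskip\noindent
(iii) {\bf Smooth extension under scale invariant conditions.}\\
The flow extends smoothly past $T$ if $R\in L^s_tL^p_x$ with $p>2$ and
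$2/p+1/s\le1$. For example, it suffices that $\int_0^T\max|R|\,dt$ or
$\int_0^T\!\int_M|R|^3$ is finite. For all other exponents the round sphere is a
counterexample. The flow also extends if the Ricci curvature is bounded below and
the volume stays away from zero (Corollary \ref{ext}).

\medskip\noindent
(iv) {\bf Persistence of necks.}\\
While the flow is close to a flat cone, the size of the region that replaces the
vertex changes by at most a fixed factor, however small that region is (Theorem
\ref{persist}). This is the estimate behind (i).

\medskip
The closest earlier work is \cite{O1,O2}. We use the static inequality of
\cite{O1}, stated below as Theorem \ref{tree}, and we do not reprove it. No result
of \cite{O2} is used, but our argument shares its plan. The following ideas appear
there: attach an asymptotically locally Euclidean (ALE) end along a fixed collar,
use the Bianchi identity to improve the decay of the Ricci tensor, and select
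times by a maximal function.

In \cite{O2} the bound on $R$ guarantees that all bubbles are Ricci-flat, and it
controls the term $-\int R^2$ in the evolution of the Einstein--Hilbert
functional. We have neither fact. Instead we use Perelman's $\mathcal F$-functional
\cite{Pe} on the region inside the collar, with a Dirichlet condition. It is almost
monotone whatever the geometry of that region may be. (Versions of $\mathcal F$ for
manifolds with boundary and for ALE spaces appear in \cite{Lo,Has,DO}.) The bubble
tree is then built only at good times, by induction on $|\Ga|$.

We do not exclude non-flat solitons with orbifold points as tangent flows, and the
constants in (ii) depend on the flow.

\section{Setup, background, previous results and notation}

Our {\it basic assumptions} are:
\begin{itemize}
\item[(a)] $M$ is a closed connected four-manifold;
\item[(b)] $g(t)$, $t\in[0,T)$, is a smooth solution of $\partial_tg=-2\Rc$ on $M$;
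\item[(c)] $T<\infty$.
\end{itemize}
One such solution is fixed throughout.

Smooth extension is known if $|\Rc|$ is bounded \cite{Se}, or if $\Rc$ is bounded
below and $\int\!\!\int|R|^3<\infty$ \cite{Wa}. An orbifold limit and an orbifold
continuation were obtained by Liu and Simon \cite{LS} when $\|R\|_{L^p}$ is bounded
for some $p>2$. Hallgren \cite{Hal} obtained them when $M$ is simply connected and
$\Rc$ and the volume are bounded below. Corollary \ref{ext} gives smooth extension in
both cases. Blow-up of $R$ at Type I singularities is proved in \cite{EMT,BD}, and on
K\"ahler surfaces all finite time singularities are of Type I \cite{CCHZ}. In high
dimensions a singularity can form with bounded $R$ \cite{O3}. Flat cones do occur as
blow-up limits in dimension four \cite{Ap}, so (i) is special to tangent flows.

\medskip\noindent{\bf Notation.}
$G=\Rc-\frac12Rg$ is the Einstein tensor. $\Ga$ is always a nontrivial finite subgroup
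of $O(4)$ acting freely on $S^3$. We write $\de$ for the flat metric, $r=|x|$, and
$C_{a,b}=\{a\le r\le b\}/\Ga$. Tensors on $C_{a,b}$ are identified with their
equivariant Cartesian components, and $|S|_k=\sum_{j\le k}r^j|\partial^jS|$. The
one-sided maximal function is
$\MM u(t)=\sup_{\sigma>0}\sigma^{-1}\int_{t-\sigma}^t|u|$. Unless stated otherwise,
the constants in $C$, $\les$ and $O(\cdot)$ depend only on the fixed solution, on $\Ga$
and on the number of derivatives. We pass to subsequences without comment.

A {\it rescaled flow} is $\lambda g(t_0+t/\lambda)$ with $t_0\in[T/2,T]$ and
$\lambda\geq1$. A {\it blow-up sequence} is a sequence of rescaled flows with
$\lambda_i\to\infty$. By the maximum principle and \cite{Ye,Zh}, a rescaled flow
satisfies
\begin{equation}\label{sob}
R\ge-\kappa,\qquad \|u\|_{L^4}^2\le A\int(4|\nabla u|^2+Ru^2)+\kappa\int u^2,
\qquad \kappa=C/\lambda,
\end{equation}
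where $A$ is independent of $\lambda$ and of time.

\medskip\noindent{\bf Limits of Ricci flows.}
We use the following results of Bamler. Here $\nu_{x,t;s}$ is the conjugate heat
kernel measure and $\NN$ is the pointed Nash entropy.

\smallskip\noindent(F1) \cite[Propositions 3.12, 3.13, Theorems 4.1, 7.1, 10.2]{B1}.
The density of $\nu_{x,t;s}$ is $\les(t-s)^{-2}$. Its mass outside
$B_s(z,\Lambda\sqrt{t-s})$ is $\les\Lambda^{-2}$ for a suitable point $z$. If $0<u<1$
solves the heat equation on $[s,t]$, then $\Phi^{-1}(u(\cdot,t))$ is
$(t-s)^{-1/2}$-Lipschitz, where $\Phi:\R\to(0,1)$ is a fixed error function. There is
$\ep_0>0$ such that $\NN_{x,t}(\tau)\ge-\ep_0$ implies $|\Rm|(x,t)\les1/\tau$.

\smallskip\noindent(F2) \cite{B2}, \cite[Theorems 2.4, 2.5, 2.10, 2.16, 2.18, 2.46]{B3}.
A pointed blow-up sequence subconverges to a limit flow, whose time slices are the
completions of their regular parts. On the regular part, metrics and heat kernels
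converge smoothly. By forward and backward pseudolocality \cite{Pe,B3}, points at
bounded distance from the base, near which the time slice has bounded geometry,
converge to regular points. Nash entropies converge and are non-increasing in $\tau$.
If $\NN_x(\tau)$ is constant, the limit is self-similar about $x$.

If the base points $(x_i,1)$ satisfy $R(x_i,1)\to0$, then
$2\int\!\!\int|\Rc|^2d\nu\,dt\le R(x_i,1)+\kappa_i\to0$. In this case the limit is the
static flow on a complete Ricci-flat orbifold $X$ with isolated singular points.
Compact subsets of its regular part then have time independent {\it copies} in $M$.

\smallskip\noindent(F3) \cite[Theorems 2.37, 2.46]{B3}.
A {\it point at time $T$} is a limit $\nu$ of kernels $\nu_{x_j,t_j}$ with
$t_j\nearrow T$. A {\it tangent flow} at $\nu$ is a limit of
$\tau_i^{-1}g(T+\tau_it)$, based at $\nu$, with $\tau_i\to0$. It is a gradient shrinking
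soliton of entropy $\NN_\nu(0)$, on an orbifold with isolated singular points. Either
it has $R>0$, or it is $\R^4$, or it is a cone $\R^4/\Ga$, whose entropy is
$-\log|\Ga|$. We call $\nu$ {\it singular} if $\NN_\nu(0)<0$. If the flow does not extend
past $T$, then a singular point exists, by the last statement of (F1).

\medskip\noindent{\bf The tree inequality.}
For a metric with an end on which $g-\de=O(r^{-q})$ with scaled derivatives, $q>1$, put
\[
E(g)=\lim_{\rho\to\infty}\Big(\int_{r<\rho}R\,d\mu_g-\mathfrak m(\rho)\Big),\qquad
\mathfrak m(\rho)=\int_{r=\rho}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x^i}{r}\,dS_\de .
\]
The first variation of $E$ is $-\int\langle G,\dot g\rangle$, and $E$ is invariant
under isotopies with displacement $O(r^{1-q})$ \cite[Lemma 2.1]{O1}.

Consider a finite rooted tree of Ricci-flat four-manifolds $(V_v,h_v)$. Each consists
of a compact piece, one exterior end, and one punctured end for each child. Every end
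has Cartesian coordinates modulo a finite group acting freely on $S^3$. The two groups
on an edge agree and are nontrivial. Put $\sigma=\log r$ on exterior ends and
$\sigma=-\log r$ on punctured ends. Along an edge $e$ from $p$ to $c$, cut both ends at
$\sigma=L_e$ and glue by $x_p=e^{-2L_e}x_c$. The length units are
$a_{\rm root}=1$ and $a_c=e^{-2L_e}a_p$. Fix $\gamma>0$ and $q>1$. Let
$\varpi=e^{-\gamma\sigma}$ on glued ends, $\varpi=r^{-q}$ on the exterior end of the root,
and $\varpi=1$ on the compact pieces. Let $\varrho=a_vr$ on ends and $\varrho=a_v$ on
compact pieces.

\begin{theo}[{OpenAI \cite[Theorem 2.2]{O1}}]\label{tree}
Fix such a tree. Let $g_i$ be metrics on the glued manifolds, with every
$L_e\to\infty$, such that $a_v^{-2}g_i\to h_v$ on compact subsets of each $V_v$. Assume
that $M_i\to0$ and that, with $C$ independent of $i$,
\[
|a_v^{-2}g_i-\de|_{20}\le C\varpi\ \text{ on all ends},\qquad
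\sum_{j\le10}\varrho^{2+j}|\nabla^j\Rc(g_i)|\le CM_i\varpi .
\]
Then $E(g_i)=o(M_i)$.
\end{theo}

\section{Necks and volume control}

\begin{defi}
An {\it $\eta$-neck of type $\Ga$ on $[a,b]\times I$} is a time independent embedding
$\Psi:C_{a,b}\to M$ with $|\Psi^*g(t)-\de|_{40}\le\eta$ for all $t\in I$. We call $a$ and
$b$ its inner and outer radius.
\end{defi}

The number $\eta>0$ is fixed and small, depending on $\Ga$. The constants in $\les$ do
not depend on it. The word {\it neck} alone means $3\eta$-neck. When we say that a
sphere of a neck bounds a domain, the domain is compact and lies on the inner side.

The injectivity radius on a neck is comparable to $r$. Hence overlapping necks of type
$\Ga$ are concentric and have comparable radial functions. A neck on $(0,b]$ in a complete
orbifold ends at a singular point whose group is conjugate to $\Ga$. We use Shi's
estimates and interior parabolic estimates on necks freely.

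\begin{lemma}\label{chart}
Consider, at one time, a neck or a chain of overlapping necks of type $\Ga$. Let
$\ep(r)=\sum_{j\le50}\sup_{C_{r/2,2r}}r^{2+j}|\nabla^j\Rm|\les\eta$. After removing an
annulus of bounded ratio at each end, there is a single chart with
$|g-\de|_{40}\les\ep(r)$. One may keep the original chart on an initial annulus, at the
cost of an error $O(\eta)$ near that annulus.
\end{lemma}

\begin{proof}
This is the construction of \cite{BKN,Ti}. The cover of an annulus of fixed ratio is simply
connected. So it carries a coframe, close to $dx$, which is parallel up to $O(\ep)$.
Average it to make it equivariant, and orthonormalize it by a constant matrix. The
Poincar\'e lemma gives an equivariant chart with error $O(\ep)$. Consecutive charts
differ by $O(\ep)$ from an isometry of the cone. Compose with these isometries
successively and interpolate on the overlaps.
\end{proof}

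The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{decay}
Consider a neck on $[a,b]\times[t-2b^2,t]$. Let $S$ be $\Rm$ or $\Rc$, extended by zero
to earlier times. Put $\omega=(a/r)^{1/2}+(r/b)^{1/2}$ and
\[
m=\MM\big(\sup_{C_{a,16a}}|S|\big)(t),\qquad
Q=\sum_{\rho\ \rm dyadic}\Big(\frac\rho b\Big)^3\frac1{b^2}\int_{t-2b^2}^t
\sup_{C_{\rho,2\rho}\cap C_{a,b}}|S| .
\]
At time $t$, for $16a\le r\le b/8$ and $j\ge0$,
\begin{align}
r^j|\nabla^jS|&\les (a/r)^{5/2}m+(b/r)^{1/2}Q,\label{d1}\\
r^{2+j}|\nabla^j\Rm|&\les\eta\big((a/r)^{1/2}+(r/b)^{3/2}\big).\label{d2}
\end{align}
If $S=\Rc$, then also
\begin{equation}\label{d3}
|\Rc|\les(a/r)^{3/4}m+Q,\qquad r^{j+1}|\nabla^{j+1}\Rc|\les(a/r)^{3/4}m+\omega Q .
\end{equation}
\end{lemma}

\begin{lemma}\label{barrier}
Suppose that $|R|\les\eta r^{-2}\omega$ on a neck on $[a,b]$, and that $w>0$ solves
$4\Delta w=Rw$. Then $w\ge\frac14\min_{r=b}w$ for $r\ge16a$.
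\end{lemma}

\begin{proof}
The function $v=1-2(a/r)^{1/2}+(r/b)^{1/2}$ satisfies $|v|\le2$ and
$\Delta v\ge r^{-2}\omega\ge Rv/4$. It is nonpositive at $r=a$ and at least $\frac12$ for
$r\ge16a$. Apply the maximum principle to $v/w$.
\end{proof}

\begin{lemma}\label{volume}
Suppose that the inner boundary of a neck on $[\rho,2\rho]\times[t_0,t_1]$ bounds a domain
of volume $v(t)$, and that $\kappa(t_1-t_0+v(t_0)^{1/2}+\rho^2)$ is small. Then
$v(t)\les\rho^4$ whenever $t-t_0\ge Cv(t_0)^{1/2}$.
\end{lemma}

\begin{proof}
Since $v'\le\kappa v$, we have $v\le2v(t_0)$. Use \eqref{sob} for a function that equals
$1$ on the domain and is cut off on the neck. This gives
$-v'=\int R\ge v^{1/2}/(2A)-C\rho^2$. So $v^{1/2}$ decreases at a definite rate whenever
$v\ge C'\rho^4$.
\end{proof}

The last lemma of this section says that no large part of $M$ is hidden behind a
singular point of a static limit.

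\begin{lemma}\label{hidden}
Suppose that a blow-up sequence converges to the static flow on a Ricci-flat orbifold $X$,
and let $p\in X$ be singular. Fix a time $t$ and a small $\rho>0$. For large $i$, the copy
of $\partial B(p,\rho)$ bounds a domain of $g_i(t)$-volume $\les\rho^4$.
\end{lemma}

\begin{proof}
Let $s=t-\rho^2$, and let $B_i$ be a $g_i(s)$-ball of fixed radius about the copy of a
regular point. We first show that all but an arbitrarily small volume of $B_i$ lies in
the copy of a compact regular set. Let $u_i$ solve the heat equation, starting at time
$s-1$ from the indicator function of a large compact regular set $W$. The heat flow on $X$
preserves constants. So $u_i(\cdot,s)$ is as close to $1$ as we wish at the centre of $B_i$,
and $u_i(\cdot,s)\ge\frac12$ on $B_i$ by (F1). Moreover
$\int u_i(\cdot,s)\le\vol W+o(1)$. The heat flow on $X$ also preserves mass, so all but an
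arbitrarily small part of this integral comes from a larger compact regular set. This proves
the assertion.

Write $d=d_X(p,\cdot)$. Fix $\Lambda$ large and then $\rho'\ll\rho$. Let $N$, $U$, $U'$ be the
copies of
\[
\{\rho<d<2\Lambda\rho\},\qquad\{\rho'<d<\Lambda\rho\},\qquad
\{\Lambda\rho/2<d<3\Lambda\rho/2\}.
\]
The heat solution starting from $1_{U'}$ at time $s$ stays below $\frac1{10}$ on $\partial N$.
By the maximum principle, $\nu_{y,t;s}(U')\le\frac1{10}$ for all $y\notin N$.

Put $u(y)=\nu_{y,t;s}(U)$, and suppose that $y\notin N$ and $u(y)\ge\frac12$. By (F1), a ball
of radius $C\rho$ carries $\frac9{10}$ of $\nu_{y,t;s}$. This ball must meet $U\setminus U'$.
By the first paragraph it lies in $U$, up to a set of arbitrarily small volume. The density
bound in (F1) then gives $u(y)\ge\frac45$.

Now $u\ge\frac45$ on the inner boundary of $N$, and $u<\frac12$ on the outer boundary. So the
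component of $M\setminus N$ containing the inner boundary has $u\ge\frac45$ throughout, and has
no other boundary. Its volume is at most $2\int u\les\rho^4$.
\end{proof}

\section{An almost monotone functional}

From now on $q=3/2$. In this section we consider a rescaled flow with $\kappa$ small, and a
neck containing $C_{1/2,100}$ over some time interval. We assume that the sphere $r=1$ bounds a
domain $K$ with $\vol K\les1$. Let $n$ be the outer normal of $\partial K$ and $H\ge2$ its mean
curvature.

We call $\mu\ge\kappa$ {\it admissible} at time $t$ if the neck reaches a radius $L\ge100$ with
$\mu L^2\le\eta$, and if the following holds with $\omega=r^{-1/2}+(r/L)^{1/2}$, for
$\frac12\le r\le L$ and $j\le50$:
\begin{equation}\label{adm}
\begin{gathered}
r^{2+j}|\nabla^j\Rm|\les\eta\omega,\qquad|\Rc|\les\mu,\qquad
r^{j+1}|\nabla^{j+1}\Rc|\les\mu\omega,\\
r^j|\nabla^j\Rm|\les\mu\quad\text{for }r\ge L/16 .
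\end{gathered}
\end{equation}
For a metric $\hat g$ on $C_{1/2,\infty}$ put
$B(\hat g)=\lim_{\rho\to\infty}\big(\int_{1\le r\le\rho}R-\mathfrak m(\rho)\big)$.
The following lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{compl}
{\rm(a)} If $\mu$ is admissible at time $t$, there is a metric $\hat g$ on $C_{1/2,\infty}$,
equal to $g(t)$ for $r\le2$, with
\begin{equation}\label{cb}
|\hat g-\de|_{30}\les\eta r^{-q},\qquad|\Rc(\hat g)|_{28}\les\mu r^{-2-q}.
\end{equation}
{\rm(b)} If two metrics agree for $r\le2$ and satisfy \eqref{cb}, then their values of $B$
differ by $O(\mu^2)$.
\end{lemma}

Suppose that $\mu(t)$ is admissible for each $t$, and choose $\hat g(t)$ as in (a). No continuity
in $t$ is required. Let $\mathcal Q(u)=\int_K(4|\nabla u|^2+Ru^2)$. By \eqref{sob},
$\|u\|_{L^4}^2\le2A\mathcal Q(u)$ on $H^1_0(K)$. Hence $\mathcal Q$ has a unique minimizer
$w$ with $w=1$ on $\partial K$. It is positive, depends smoothly on $t$, and solves
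$4\Delta w=Rw$. Put $w^2=e^{-f}$, $\Rc_f=\Rc+\nabla^2f$, $f_n=\partial_nf$, and
\[
J=\mathcal Q(w),\qquad\EE=J+B(\hat g),\qquad
D=\int_K|\Rc_f|^2w^2+\int_{\partial K}f_n^2+\kappa^2 .
\]

\begin{lemma}\label{mono}
We have $\|w\|_{L^4}\les1$, $|\EE|\les1$ and $\int_K|\Rc|^2w^2\les D$. For $t_1<t_2$,
\begin{equation}\label{energy}
\int_{t_1}^{t_2}D\le\EE(t_2)-\EE(t_1)+C\Big(\mu(t_1)^2+\mu(t_2)^2+\int_{t_1}^{t_2}\mu^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $w_0$ be a cut-off function supported in $C_{1/2,1}$ and equal to $1$ on $\partial K$. Then
$J+\mathcal Q(w-w_0)=\mathcal Q(w_0)\les1$ and $J\ge-\kappa\int w^2$. This bounds $\|w\|_{L^4}$
and $|J|$. By \eqref{cb}, $|B|\les1$.

Testing the equation with $(w-1)_+$ gives $\|(w-1)_+\|_{L^4}\les\kappa$. Since
$4\Delta w\ge-\kappa w$, local estimates give $w-1\les\kappa(1-r)$ near $\partial K$. Hence
$f_n\les\kappa$, and in particular $f_n\le1$.

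The equation for $w$ reads $2\Delta f-|\nabla f|^2+R=0$. It implies
\begin{equation}\label{ids}
\dv(e^{-f}\Rc_f)=0,\qquad \Delta f-|\nabla f|^2=-\tr\Rc_f,\qquad|\nabla f|^2+R=2\tr\Rc_f .
\end{equation}
Thus $|\nabla f|^2\le4|\Rc_f|+\kappa$. The weighted Reilly formula gives
\[
\int_K|\nabla^2f|^2e^{-f}=\int_K\big((\tr\Rc_f)^2-\Rc_f(\nabla f,\nabla f)\big)e^{-f}
-\int_{\partial K}(H-f_n)f_n^2\les D .
\]
Therefore $\int_K|\Rc|^2w^2\les D$.

As $w$ is a minimizer, we may differentiate $J$ with $w$ held fixed. Integrating by parts,
\begin{align*}
J'&=\int_K\big(2\Rc(\nabla f,\nabla f)+\Delta R+2|\Rc|^2-R(|\nabla f|^2+R)\big)e^{-f}\\
&=2\int_K\langle\Rc,\Rc_f\rangle e^{-f}+\int_{\partial K}\big(\partial_nR+2(R-\Rc(n,n))f_n\big).
\end{align*}
By \eqref{ids}, $\int_K\langle\nabla^2f,\Rc_f\rangle e^{-f}=\int_{\partial K}f_n\Rc_f(n,n)$. On
$\partial K$ we have $\Rc_f(n,n)=G(n,n)+\frac12f_n^2-Hf_n$. Hence
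\begin{align}
J'&=2\int_K|\Rc_f|^2e^{-f}+\int_{\partial K}\big((2H-f_n)f_n^2+\partial_nR+(3R-4\Rc(n,n))f_n\big)\notag\\
&\ge D+\int_{\partial K}\partial_nR-C\mu^2.\label{Jp}
\end{align}

Now let $t<t'\le t+2$ and $\bar\mu=\mu(t)+\mu(t')+\int_t^{t'}\mu$. Put
$g_s=\hat g(t)+\chi\,(g(s)-g(t))$, where $\chi=1$ for $r\le2$ and $\chi=0$ for $r\ge3$. These
metrics satisfy \eqref{cb} with $\bar\mu$ in place of $\mu$. For $h=-2\Rc$ we have
$\dv h-d\tr h=dR$. So
\[
\frac d{ds}B(g_s)=-\int_{r\ge1}\langle G(g_s),\partial_sg_s\rangle-\int_{\partial K}\partial_nR
=-\int_{\partial K}\partial_nR+O(\bar\mu\,\mu(s)).
\]
Lemma \ref{compl}(b) gives $B(g_{t'})=B(\hat g(t'))+O(\bar\mu^2)$. Adding \eqref{Jp}, we obtain
\eqref{energy} on $[t,t']$. For a longer interval, choose in each unit subinterval a time at which
$\mu^2$ is at most its mean there, and sum.
\end{proof}

\section{Behaviour of the flow inside a long neck}

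We prove the next two statements together, by induction on $|\Ga|$.

\begin{theo}\label{persist}
There is $C_0=C_0(\Ga)$ such that for each $b\in(0,1]$ there is $\ep>0$ with the following property.
Consider a rescaled flow with $\lambda\ge1/\ep$ which has an $\ep$-neck of type $\Ga$ on
$[\ep,1/\ep]\times[-1-b^2/2,1+b^2/2]$. Assume that its inner boundary bounds a domain of volume at
most $\ep$ at these times. Let $\Omega$ be the union of this domain and $C_{\ep,4}$.

Suppose that, at some time $t_0\in[-1,1]$, $\Omega$ contains an $\eta$-neck of type $\Ga$ on $[a,b]$,
with $a\le\ep$. Then $\Omega$ contains an $\eta$-neck of type $\Ga$ on $[C_0a,1]\times[-1,1]$.
\end{theo}

We call a sequence of necks $\Psi_i$ {\it frozen} on intervals $I_i$ if
$|\Psi_i^*g_i(t)-\Psi_i^*g_i(t')|_{40}\to0$, uniformly on the necks and for $t,t'\in I_i$.

\begin{prop}\label{long}
Let $g_i$ be a blow-up sequence defined on $[-\ell_i,\ell_i]$, where $\ell_i\to\infty$ and
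$\kappa_i\ell_i\to0$. Assume:
\begin{itemize}
\item[(i)] there is an $\eta$-neck of type $\Ga$ on $[1,\sqrt{\ell_i}]\times[-\ell_i,\ell_i]$;
\item[(ii)] its inner boundary bounds a domain of volume $o(\ell_i^2)$ at time $-\ell_i$;
\item[(iii)] on this neck, $\lim_{\Lambda\to\infty}\limsup_{i}\sup_{r\ge\Lambda}r^2|\Rm|=0$.
\end{itemize}
Let $|t_i|\le\ell_i/2$. Then:
\begin{itemize}
\item[(a)] the flows $g_i(t_i+\cdot)$, based on the neck at a fixed radius, subconverge to the static
flow on a Ricci-flat orbifold $X$ with one end, asymptotic to $\R^4/\Ga$;
\item[(b)] let $\Psi_i$ be $2\eta$-necks of type $\Ga$ for $g_i(t_i)$, lying inside the sphere
$r=\sqrt{\ell_i}/100$, with inner radii bounded below and outer radii tending to infinity. Then they are
frozen on $[-\ell_i/2,\ell_i/2]$.
\end{itemize}
\end{prop}

By the Bishop--Gromov inequality, an orbifold as in (a) is either the cone $\R^4/\Ga$, or it is not flat
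and all its singular points have groups of order less than $|\Ga|$.

\begin{proof}[Proof of Proposition \ref{long}]
We assume both statements for groups of smaller order, and we drop the index $i$.

\medskip\noindent{\bf Step 1. The error at the collar.}
Fix a small $a>0$. Constants do not depend on $a$, except in Steps 3, 4 and 6. Rescale by a fixed factor so
that the neck begins at radius $a/1000$, and let $K$ be bounded by $r=1$. For $t\ge-7\ell/8$, Lemma
\ref{volume} gives $\vol K\les1$. By \eqref{d2} and Lemma \ref{barrier}, $w\ge\frac14$ on $C_{a/2,1}$. Since
$\int_K|\Rc|^2w^2\les D$, interior estimates give
\begin{equation}\label{loc}
\sup_{C_{r,2r}}|\Rc|(t)\les r^{-2}\Big(r^{-2}\int_{t-r^2}^tD\Big)^{1/2},\qquad a\le r\le\tfrac14 .
\end{equation}
(The definition of $D$ and this bound do not involve $\mu$.)

Put $\alpha=a^{1/4}$ and $u=\sup_{C_{\alpha,16\alpha}}|\Rc|$. Apply \eqref{d1} on $[a,\frac12]$, and use
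\eqref{loc} and the $L^2$ bound for $\MM$. We get
\[
\alpha^{3/4}\|u\|_{L^2(t_1,t_2)}\les\alpha^{3/4}\big(a^{1/2}\alpha^{-5/2}+\alpha^{-1/2}\big)
\|\sqrt D\|_{L^2(t_1-1,t_2)}= 2a^{1/16}\|\sqrt D\|_{L^2(t_1-1,t_2)}.
\]
Given radii $b\to\infty$ with $b\le\sqrt\ell/10$, define
\[
\mu(t)=\alpha^{3/4}\MM\big(1_{[t-2b^2,t]}u\big)(t)+\zeta b^{-2}.
\]
By (iii) we can choose $\zeta\to0$ so that $\zeta b^{-2}$ bounds three things: $\kappa$, the quantity $Q$ of Lemma
\ref{decay} on $[\alpha,b]$, and $r^j|\nabla^j\Rm|$ for $b/256\le r\le b/8$, $j\le50$. By \eqref{d2},
$\mu\les\eta a^{1/16}+o(1)$.

Now \eqref{d2} and \eqref{d3} show that $\mu(t)$ is admissible, with $L=\min\{b/8,(\eta/\mu)^{1/2}\}$. Note that if
$L<b/8$, the last condition in \eqref{adm} follows from the first. Moreover,
\begin{equation}\label{mu}
\int_{t_1}^{t_2}\mu^2\les a^{1/8}\int_{t_1-3b^2}^{t_2}D+o(b^{-4})(t_2-t_1).
\end{equation}

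\medskip\noindent{\bf Step 2. Choice of a time interval.}
Our aim is to prove that, if $a$ is small enough,
\begin{equation}\label{aim}
\ell\int_{-2\ell/3}^{2\ell/3}D\to0 .
\end{equation}
Let $\mathcal S$ be the supremum of $\ell^{-1}h^2\int_ID$ over intervals $I$ of length $2h$ whose concentric dilate $10I$
lies in $[-3\ell/4,3\ell/4]$. It suffices to show that $\mathcal S\to0$. Suppose that $\mathcal S\ge2c>0$, and choose $I$
attaining at least $\mathcal S/2$.

By \eqref{energy} with $b=\sqrt\ell/10$, we have $\int_ID\les1+h$. Hence $h\to\infty$. We can cover $5I$ by ten
competing intervals of half the length of $I$. With $d^2=h^{-1}\int_{5I}D$, this gives
\begin{equation}\label{double}
hd^2\le80\int_ID,\qquad h^2d^2\ge c .
\end{equation}
Now take $b=\sqrt h/4$. By \eqref{energy}, \eqref{mu} and $|\EE|\les1$, we have $hd^2\les1+a^{1/8}hd^2$. So $d\to0$.

By \eqref{mu}, \eqref{double} and the weak type inequality for the maximal function, there are times
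$t_\pm\in3I\setminus I$, one on each side of $I$, such that
\begin{equation}\label{good}
\mu(t_\pm)\les d,\qquad\sup_{0<\sigma\le h}\frac1\sigma\int_{t_\pm-\sigma}^{t_\pm+\sigma}D\les d^2 .
\end{equation}

\medskip\noindent{\bf Claim.} $\EE(t_\pm)=o(d)$.

\medskip
To prove this, translate the time in question to $0$. By \eqref{loc} and \eqref{good}, $R\to0$ at time $1$ on
$C_{1/4,1/2}$. So (F2) gives a static limit $X$. Since $\vol K\les1$, the part of $X$ inside the neck is compact. By (iii)
the end of $X$ is asymptotic to $\R^4/\Ga$. The metrics $\hat g(0)$ subconverge locally to a Ricci-flat metric
$\hat g_\infty$ satisfying the first bound in \eqref{cb}.

\medskip\noindent{\bf Step 3. The Claim when $X$ is not flat.}
Let $p$ be a singular point of $X$. Its group $\Ga_p$ has smaller order than $\Ga$. By Lemma \ref{hidden}, the flows satisfy
the hypotheses of Theorem \ref{persist} for $\Ga_p$, with $b=1$, at a small fixed scale $r_p$ around $p$. Let $\rho$ be the
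infimum of the inner radii of the $\eta$-necks of type $\Ga_p$ around $p$, at time $0$, with outer radius $r_p$. Then
$0<\rho\to0$. The theorem gives an $\eta$-neck on
\[
[2C_0\rho,r_p]\times[-r_p^2,r_p^2].
\]
Apply Proposition \ref{long} for $\Ga_p$ at the scale $2C_0\rho$, over a time interval whose unscaled length tends to zero
slowly. Hypothesis (ii) follows from Lemma \ref{hidden}, and (iii) from \eqref{d2}. We obtain a static limit $X_p$. If it
were flat, Lemma \ref{chart} would give $\eta$-necks at time $0$ with inner radius $o(\rho)$. So $X_p$ is not flat.

Repeat this at the singular points of $X_p$, and so on. The orders of the groups decrease, so we obtain a finite tree. By
Lemma \ref{hidden}, its pieces and necks exhaust $K$. At the root we replace the end of $X$ by $\hat g_\infty$.

We check the hypotheses of Theorem \ref{tree} for $g(0)$ on $K$, completed by $\hat g(0)$, with $M_i=d$. Constants may now
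depend on the tree. Consider an edge joining the scales $a_c\ll a_p$. By \eqref{d2} and Lemma \ref{chart}, its neck has a
chart with
\[
|g-\de|_{40}\les(a_c/r)^{1/2}+(r/a_p)^{3/2}.
\]
The rescaled charts subconverge at both ends, and we use their limits as the end charts of the vertices. This gives the metric
bounds with $\gamma=\frac12$.

Next, $w$ is bounded below on compact subsets of the regular part of each vertex $v$ for $|t|\le c'a_v^2$, and on the neck of
each edge for $|t|\le c'a_p^2$. To see this, descend from the collar, using the Harnack inequality on vertices and Lemma
\ref{barrier} on necks. Hence \eqref{loc} holds on these sets. By \eqref{good} we get
$a_v^{2+j}|\nabla^j\Rc|\les d$ on the compact pieces. On each neck we get $m\les d/a_c^2$ and $Q\les d/a_p^2$, so that
\eqref{d1} yields
\[
r^{2+j}|\nabla^j\Rc|\les d\big((a_c/r)^{1/2}+(r/a_p)^{3/2}\big).
\]
On the end of the root we use \eqref{cb} and $\mu(0)\les d$. Theorem \ref{tree} now gives
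\[
\int_KR+B(\hat g(0))=o(d).
\]
The same bounds give $\|R\|_{L^2(K)}\les d$. Since $\mathcal Q(w-1)=-\int_KR(w-1)$, we get $\|w-1\|_{L^4}\les d$. Finally
$J=\int_KRw$, so $J-\int_KR=O(d^2)$. Thus $\EE(0)=o(d)$.

\medskip\noindent{\bf Step 4. The Claim when $X$ is flat.}
Here nothing is known near the vertex except a volume bound, and we use a Pohozaev identity. By analyticity,
$\hat g_\infty$ is flat. So the dilation field $\xi$ of $X$, which satisfies $\nabla\xi=g$, extends over the end with respect
to $\hat g_\infty$. Integrating the equations for the equivariant developing map gives $\xi=x+O(r^{1-q})$, with scaled
derivatives.

Cut $\xi$ off near the vertex, at a distance that tends to zero slowly, and transfer it to $K$. Lemma \ref{hidden} and
$\|w\|_{L^4}\les1$ give $\int_K|\nabla\xi-g|^2w^2\to0$. Since $D(0)\les d^2$, it follows that
\begin{equation}\label{poh}
\int_K\langle\Rc_f,\nabla\xi-g\rangle w^2=o(d).
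\end{equation}
We have $\int_{\partial K}f_n=-J/2$, and so $\int_K\tr\Rc_f\,w^2=J/2$. By \eqref{ids} and an integration by parts on $\partial K$,
\begin{align*}
\int_K\langle\Rc_f,\nabla\xi\rangle w^2&=\int_{\partial K}\Rc_f(\xi,n)
=\int_{\partial K}\big(G(\xi,n)+\tfrac12\langle\xi,n\rangle f_n^2-f_n\dv_{\partial K}\xi\big)\\
&=\int_{\partial K}G(\xi,n)+\tfrac32J+o(d),
\end{align*}
because $\dv_{\partial K}\xi\to3$. Hence \eqref{poh} says that $J=-\int_{\partial K}G(\xi,n)+o(d)$.

On the end, $\dv(G(\xi))=-R+\langle G,\nabla\xi-\hat g\rangle$. The linearization of this identity at $\de$ shows that
$\int_{r=\rho}G(\xi,n)=-\mathfrak m(\rho)+O(\rho^{2-2q})$. Therefore
\[
B(\hat g(0))=\int_{\partial K}G(\xi,n)+\int_{r\ge1}\langle G,\nabla\xi-\hat g\rangle .
\]
Here $|G|\les d\,r^{-2-q}$, while $|\nabla\xi-\hat g|$ is $O(r^{-q})$ and tends to zero locally. By dominated convergence the
last integral is $o(d)$. Adding the two identities proves the Claim.

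\medskip\noindent{\bf Step 5. Proof of \eqref{aim}.}
Use \eqref{energy} on $[t_-,t_+]$, together with \eqref{mu}, \eqref{double} and the Claim:
\[
hd^2/80\le o(d)+Cd^2+Ca^{1/8}hd^2+o(1/h).
\]
As $h\to\infty$ and $h^2d^2\ge c$, every term on the right except the third is $o(hd^2)$. This is a contradiction if $a$ was
chosen small enough.

\medskip\noindent{\bf Step 6. Conclusion.}
By \eqref{aim}, $\int_{t_i-2}^{t_i+2}D\to0$ for any $|t_i|\le\ell/2$. So (a) follows as at the end of Step 2.

For (b), take $b=\sqrt\ell/10$ and put $e(t)=\mu(t)+(\int_{t-1}^tD)^{1/2}$. By \eqref{aim}, \eqref{mu} and the
Cauchy--Schwarz inequality, $\int_{-\ell/2}^{\ell/2}e\to0$. We claim that $r^j|\nabla^j\Rc|\le Ce(t)$ on $\Psi$, for $j\le40$,
at all times $|t|\le\ell/2$ at which $\Psi$ is a $3\eta$-neck. Outside $K$ this is \eqref{d3}.

Inside $K$, take any sequence of such times and the limit $X$ given by (a). The limit of $\Psi$ does not contain a singular
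point $p$ of $X$, even on its inner boundary. Otherwise, in a local cover at $p$, its lift would contain the complement of a
strictly convex set with $p$ on the boundary. That complement overlaps its translates under $\Ga_p$, which contradicts the
injectivity of $\Psi$. So $\Psi\cap K$ stays in a compact subset of the regular part. There $w$ is bounded below by the Harnack
inequality, and interior estimates give the claim.

Integrating $\partial_tg=-2\Rc$ shows that $\Psi$ remains a $3\eta$-neck and is frozen.
\end{proof}

\section{Persistence of necks}

\begin{proof}[Proof of Theorem \ref{persist}]
It suffices to prove the conclusion for large $i$ along any sequence of flows with $\ep=\ep_i\to0$. All necks below have type
$\Ga$ and lie in $\Omega$. They are concentric with the given $\ep$-neck. The constant $C_0$ is fixed in Step 2, and
$\theta=1/(4C_0)\le\frac14$.

Put $s_0=b^2/8$ and $s_j=\theta^js_0$. For $|t|\le1+s_0$, let $a_j(t)$ be the infimum of the inner radii of $\eta$-necks on
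$[a,1]\times[t-s_j,t+s_j]$. Then $a_0\le\ep$. For fixed $i$, all $a_j(t)$ are bounded below in terms of the injectivity radius.
So there is a first $j=j(t)$ with $a_{j+1}>\theta a_j$, and $j(t)$ is bounded for fixed $i$. Write $s(t)=s_{j(t)}$ and
$a(t)=a_{j(t)}(t)$. Note that
\begin{equation}\label{aj}
a_j\le\ep s_j/s_0\qquad\text{for }j\le j(t).
\end{equation}
We work with necks whose inner radii are at most $1+\theta$ times these infima.

\medskip\noindent{\bf Step 1.} {\it For any sequence of times $t$, every $2\eta$-neck of $g(t)$ with outer radius at least $b$ is
frozen on $[t-s(t)/4,t+s(t)/4]$.}

Write $s=s(t)$. We first show that for each fixed $c>0$ and $k\geq0$,
\begin{equation}\label{outer}
r^{2+k}|\nabla^k\Rm|\to0\quad\text{uniformly for }r\ge c\sqrt s\text{ and times in }[t-s,t+s].
\end{equation}
If $r$ stays away from zero, this follows from the hypothesis. If $r\to0$, choose $j<j(t)$ with $s_j$ comparable to $r$. Then
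$a_j\ll r\ll\sqrt{s_j}$ by \eqref{aj}, and we apply \eqref{d2} to the $j$th neck.

Next, let $v_j$ be the largest volume enclosed by the $j$th neck during $[t-s_j,t+s_j]$. Then $v_0\to0$. Suppose that $v_j/s_j^2$ is
small. The $(j+1)$st neck begins inside the sphere $r=Ca_j$ of the $j$th neck, so Lemma \ref{volume} gives $v_{j+1}\les a_j^4$. By
\eqref{aj} and induction, $v_j/s_j^2\to0$ uniformly for $j\le j(t)$.

So Proposition \ref{long} applies at the scale $a(t)$, on the time interval $[t-s/2,t+s/2]$. Its hypothesis (iii) follows from
\eqref{d2} and \eqref{outer}. Let $X$ be the limit at time $t$. By part (b) and \eqref{outer}, a $2\eta$-neck of $g(t)$ is frozen on
$[t-s/4,t+s/4]$, provided that its inner radius divided by $a(t)$ is bounded below.

If $X$ were flat, Lemma \ref{chart} would give an $\eta/2$-neck of $g(t)$ on $[\theta a(t)/2,1]$. This neck would be frozen, contradicting
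$a_{j(t)+1}>\theta a(t)$. So $X$ is not flat, and it has no singular point with group $\Ga$. Hence no neck of $g(t)$ with outer radius at
least $b$ has inner radius $o(a(t))$. This proves Step 1.

\medskip\noindent{\bf Step 2.} {\it Let $I$ be intervals with $|I|\le N\inf_Is(\cdot)$, where $N$ is fixed. If $g(t)$ has an $\eta$-neck on
$[a,b]$ for some $t\in I$, with $a\to0$, then for large $i$ there is an $\eta$-neck on $[C_0a,1]\times I$.}

By Step 1, the given neck is a $2\eta$-neck during $[t-s(t)/4,t]$. So \eqref{d2} and \eqref{outer} give
$r^{2+k}|\nabla^k\Rm|\les(a/r)^{1/2}+o(1)$ at time $t$, for $16a\le r\le4$. Lemma \ref{chart} produces an $\eta/2$-neck of $g(t)$ on
$[C_0a,1]$, where $C_0$ depends only on $\Ga$. At most $4N+2$ applications of Step 1 show that it is frozen on $I$.

\medskip\noindent{\bf Step 3.} {\it $s(t)$ is bounded below on $[-1,1]$, uniformly in $i$.}

Otherwise choose times $t$ with $s(t)\to0$. If there is a time $t'$ with $|t'-t|\le s(t)/\theta$ and $s(t')<s(t)$, replace $t$ by $t'$ and
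repeat. Each replacement reduces $s$ by at least the factor $\theta$. So the process stops, and the total displacement tends to zero.

At the final time $t$, with $j=j(t)\ge1$, Step 2 applies to $I=[t-s_{j-1},t+s_{j-1}]$. It gives $a_{j-1}\le2C_0a_j$. But $a_j\le\theta a_{j-1}$
by the definition of $j(t)$, and $2C_0\theta<1$. This is a contradiction.

\medskip
The theorem now follows from Step 2 with $I=[-1,1]$. This completes the induction.
\end{proof}

\section{Tangent flows, and extension of the flow}

\begin{theo}\label{main}
Under the basic assumptions, no tangent flow at time $T$ is a flat cone $\R^4/\Ga$ with $\Ga\ne\{1\}$. Every tangent flow at a singular point
has $R>0$.
\end{theo}

\begin{proof}
The second statement follows from the first and (F3). Suppose that $\R^4/\Ga$ is a tangent flow at $\nu$. Then $\NN_\nu(0)=-\log|\Ga|$. Let $2c_0$
be the measure of $C_{1/2,1}$ under the Gaussian probability measure of this soliton at time $-1$.

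Define $\beta(\tau)$ as the infimum of $a/\sqrt\tau$ over the $\eta$-necks of type $\Ga$ for $g(T-\tau)$ on $[a,\sqrt\tau]$ whose
$\nu_{T-\tau}$-measure is at least $c_0$. Put $\beta(\tau)=1$ if there is no such neck. By assumption, $\liminf_{\tau\to0}\beta(\tau)=0$. By
smoothness, $\beta$ is bounded below on $[\tau_0,T]$ for each $\tau_0>0$.

\medskip\noindent{\bf Claim 1.} {\it If $\beta(\tau_i)\to0$, then every tangent flow along $\tau_i$ is $\R^4/\Ga$.}

By (F1), the rescaled necks stay at bounded distance from the base. By (F2), they converge to a neck on $(0,1]$ in the time $-1$ slice of the tangent
flow. It ends at an orbifold point $x$ with group $\Ga$. The tangent flow of this soliton at $x$ is $\R^4/\Ga$, so $\NN_x(0)=-\log|\Ga|$.

The Nash entropies at two base points, evaluated at a common earlier time, differ by $o(1)$ as that time tends to $-\infty$ \cite[Corollary 5.11]{B1}.
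Hence $\NN_x(\tau)$ tends to the entropy of the soliton, $-\log|\Ga|$, as $\tau\to\infty$. By monotonicity $\NN_x$ is constant. So the flow is
self-similar about $x$ before time $-1$. It therefore equals its own tangent flow at $x$, which is $\R^4/\Ga$.

\medskip\noindent{\bf Claim 2.} {\it Let $b=1/(4C_0)$. There is $\beta_0>0$ such that $\beta(\tau)\le\beta_0$ implies $\tau/b^2<T$ and
$\beta(\tau/b^2)\le\beta(\tau)/2$.}

Otherwise there are counterexamples with $\beta(\tau_i)\to0$, and hence $\tau_i\to0$. Rescale lengths by $b/\sqrt{\tau_i}$, and translate time so that
$T-\tau_i$ becomes $1$. Then $T$ becomes $1+b^2$, and $T-\tau_i/b^2$ becomes $b^2$. By Claim 1 and Lemma \ref{hidden}, the hypotheses of Theorem
\ref{persist} hold for large $i$, with $t_0=1$ and $a\le2b\beta(\tau_i)$. We obtain an $\eta$-neck on $[2C_0b\beta(\tau_i),1]$ at time $b^2$. It is
concentric with the limiting cone, so its measure is at least $c_0$. Thus $\beta(\tau_i/b^2)\le\beta(\tau_i)/2$, a contradiction.

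\medskip
Choose $\tau$ with $\beta(\tau)\le\beta_0$. Iterating Claim 2 gives $\tau/b^{2k}<T$ for every $k$, which is impossible.
\end{proof}

\begin{coro}\label{rate}
At each singular point $\nu$ we have $\liminf_{t\nearrow T}(T-t)\int_MR\,d\nu_t>0$. If the flow does not extend smoothly past $T$, then for
$1\le p\le\infty$
\[
\liminf_{t\nearrow T}\,(T-t)^{1-2/p}\|R(\cdot,t)\|_{L^p(M,g(t))}>0 .
\]
\end{coro}

\begin{proof}
Both quantities are scale invariant, and $R$ is bounded below. Suppose that one of the inequalities fails along $t_i\nearrow T$. Take a tangent flow at a
singular point, along $\tau_i=T-t_i$. By smooth convergence, $R=0$ on its regular part at time $-1$. This contradicts Theorem \ref{main}.
\end{proof}

\begin{coro}\label{ext}
The flow extends smoothly past $T$ under each of the following conditions:
\begin{itemize}
\item[(a)] $\liminf_{t\nearrow T}(T-t)\max_MR\le0$;
\item[(b)] $t\mapsto\|R(\cdot,t)\|_{L^p}$ lies in $L^s(0,T)$, where $2<p\le\infty$, $1\le s\le\infty$ and $2/p+1/s\le1$;
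\item[(c)] $\Rc\ge-Cg$ and $\vol(M,g(t))\ge1/C$ on $[0,T)$, for some $C$.
\end{itemize}
\end{coro}

\begin{proof}
Cases (a) and (b) follow from Corollary \ref{rate}, since $(T-t)^{2/p-1}\notin L^s(0,T)$. In case (c), Hallgren \cite{Hal} shows that every tangent flow at a
singular point is a static Ricci-flat cone. By Theorem \ref{main} there are no singular points.
\end{proof}

\appendix
\section{Proof of the decay estimates}\label{appA}

We prove Lemma \ref{decay}. For \eqref{d1} we may replace $\Rc$ by $G$. The tensor $S$ solves $\partial_tS=\Delta S+\Rm*S$, so
\begin{equation}\label{int}
r^j|\nabla^jS|(x,s)\les r^{-2}\int_{s-r^2}^s\sup_{C_{r/2,2r}}|S| .
\end{equation}
In Cartesian components on the cover,
\[
(\partial_t-\Delta_\de)S=O(\eta)r^{-2}|S|_2,\qquad PS=O(\eta)r^{-1}|S|_1 .
\]
The second equation is the Bianchi identity. Here $P$ is the flat divergence if $S=G$, and the flat exterior derivative in the first two indices if $S=\Rm$. In both
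cases every constant tensor $e$ equals $P^*Y$ for a linear field $Y$, namely a multiple of $e(y,\cdot)$ or of $y\wedge e$.

Let $\chi=1$ on $C_{8a,b/4}$, with support in $C_{4a,b/2}$. Let $\vartheta(s)$ be the square of a cut-off function which vanishes for $s\le t-b^2$ and equals $1$ for
$s\ge t-b^2/2$. For a small constant $\eta_0\ge\eta$, to be fixed, and $|s-s'|\le r^2$,
\[
r^2|\vartheta'|\le\eta_0\vartheta+C_{\eta_0}(r/b)^4,\qquad\vartheta(s)\le2\vartheta(s')+C(r/b)^4 .
\]
The terms $(r/b)^4$ are needed only for $s\le t-b^2/4$. Put $\tilde S=\vartheta\chi S$ and $F=(\partial_t-\Delta_\de)\tilde S$. For a tensor $U$ and dyadic $\rho$, write
$[U]_\rho=\MM(\sup_{C_{\rho,2\rho}}|U|)(t)$, and set $N(\rho)=[\tilde S]_\rho$. By \eqref{int},
\begin{equation}\label{src}
\rho^2[F]_\rho+\rho[P\tilde S]_\rho\les\eta_0\max_{\rho/4\le\rho'\le4\rho}N(\rho')+m1_{\{\rho\le32a\}}+Q_\rho,
\qquad\sum_\rho Q_\rho\les C_{\eta_0}Q .
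\end{equation}

We have $\tilde S=k*F$, where $k$ is the Euclidean heat kernel. At a point with $|x|\sim r$, the part of $F$ on $C_{\rho,2\rho}$ acts through a kernel in time bounded by
$C\rho^4(\max(r,\rho)^2+\sigma)^{-2}$. For kernels $\phi(\sigma)=(c+\sigma)^{-p}$, $p\ge2$, one has $\MM(\phi*u)\les\|\phi\|_{L^1}\MM u$. Hence
\begin{equation}\label{pot}
N(r)\les\sum_\rho\min\{1,(\rho/r)^2\}\,\rho^2[F]_\rho .
\end{equation}

The Bianchi identity improves the exponent. Let $\psi(y)=1$ for $|y|\le r/4$ and $\psi(y)=0$ for $|y|\ge r/2$. The kernel $k(x-y,\sigma)-\psi(y)k(x,\sigma)$ is
$O(|y|(r^2+\sigma)^{-5/2})$ for $|y|\le r/4$. So it satisfies \eqref{pot} with exponent $3$ in place of $2$.

It remains to estimate $\int\!\!\int k(x,s-s')\langle F,\psi e\rangle\,dy\,ds'$ for constant $e=P^*Y$. We have $\psi e=P^*(\psi Y)$ up to a bounded term supported where
$|y|\sim r$, and that term is already accounted for. Since $PF=(\partial_t-\Delta_\de)P\tilde S$, the rest equals
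\[
\int\!\!\int\big\langle P\tilde S,\ (-\partial_{s'}-\Delta_y)\big(k(x,s-s')\psi Y\big)\big\rangle\,dy\,ds'.
\]
The second factor is $O(|y|(r^2+\sigma)^{-3})$, plus a term $O(r^{-1}(r^2+\sigma)^{-2})$ supported where $|y|\sim r$. So this integral contributes at most
$C\sum_{\rho\le r}(\rho/r)^4\rho[P\tilde S]_\rho$. Altogether,
\[
N(r)\les\eta_0\sum_\rho\min\{1,(\rho/r)^3\}N(\rho)+(a/r)^3m+C_{\eta_0}Q .
\]
The sum is a bounded operator for each of the weights $r^{-5/2}$ and $r^{-1/2}$. Fix $\eta_0$ small and absorb it. With \eqref{int} this proves \eqref{d1}. For $S=\Rm$ we have
$m\les\eta a^{-2}$ and $Q\les\eta b^{-2}$, which gives \eqref{d2}.

For \eqref{d3} we use
\[
(\partial_t-\Delta)\nabla\Rc=\Rm*\nabla\Rc+\nabla\Rm*\Rc .
\]
By \eqref{d2} with outer radius $b/2$, we have $r^{2+j}|\nabla^j\Rm|\les\eta\omega$ at all the times involved. Put $N_0(r)=[\vartheta\Rc]_r$ and
$N_1(r)=r[\vartheta\chi\nabla\Rc]_r$. Apply \eqref{src} and \eqref{pot} to $\nabla\Rc$, with the additional source term, and integrate $\nabla\Rc$ inwards along rays. This gives
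\begin{align*}
N_1(r)&\les\sum_\rho\min\{r/\rho,\rho/r\}\big(\eta_0N_1(\rho)+\eta\omega(\rho)N_0(\rho)\big)+(a/r)m+(r/b)Q,\\
N_0(r)&\les Q+m1_{\{r\le32a\}}+\sum_{\rho\ge r}N_1(\rho).
\end{align*}
Let $W_0=(a/r)^{3/4}m+Q$, $W_1=(a/r)^{3/4}m+\omega Q$, and $Z=\sup N_0/W_0$. Since $\omega W_0\les W_1$, the first inequality gives $N_1\les(1+\eta Z)W_1$. Since
$\sum_{\rho\ge r}W_1(\rho)\les W_0(r)$, the second gives $Z\les1+\eta Z$. So $Z\les1$. Interior estimates for $\nabla\Rc$ give the higher derivatives in \eqref{d3}. \qed

\section{Attaching an ALE end}\label{appB}

We prove Lemma \ref{compl}. We work equivariantly on $\R^4$, in scaled H\"older norms. Since $\Ga$ fixes no nonzero vector, an equivariant vector field vanishes at $0$ and has mean
zero on spheres. We write $\de^*V=\frac12\mathcal L_Vg$.

\medskip\noindent{\bf Proof of (a). Step 1.}
By Lemma \ref{chart}, we may change the chart for $r\ge3$ so that $|g-\de|_{40}\les\eta\omega$, and so that $|g-\de|_{40}\les\mu L^2$ on $C_{L/4,L/2}$. Let $\psi=1$ for $r\le L/4$ and
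$\psi=0$ for $r\ge L/2$, and put $g_0=\de+\psi(g-\de)$. Integrating the bound for $\nabla\Rc$ from $r=\sqrt L$ gives
\[
\Rc(g_0)=c_0\psi+O(\mu\omega),\qquad|c_0|\les\mu,
\]
where $c_0$ is a constant invariant tensor.

Consider tensors $S=c\psi+S'$ on $\R^4$, with $c$ constant. Let $\|S\|$ be $|c|$ plus the scaled $C^{32,1/2}$ norm of $S'$ with weight $(1+r)^{-1/2}+(r/L)^{1/2}$ for $r\le L$ and
$(L/r)^{2+q}$ for $r\ge L$. Let $u$ be the decaying solution of $-\frac12\Delta u=S$. The weight is summable over dyadic radii, uniformly in $L$. So $|\partial^2u|\les\|S\|$, and
$|u|\les\|S\|L^2\min\{1,(L/r)^q\}$, with the corresponding derivative bounds.

The $1$-jet of $u$ at $0$ equals $\mathcal L_Y\de$ for an equivariant polynomial field $Y$ of degree at most two, depending linearly on $S$. Put
\[
h=u-\mathcal L_{\psi Y}\de,\qquad V=\dv u-\tfrac12d\tr u,
\]
with flat operators. For $\frac12\le r\le L$ we have $h=O(\|S\|r^2)$, and $V=O(\|S\|r)$ because $V(0)=0$. Also $D\Rc_\de(h)-\de^*V=S$. It follows that
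\[
\Rc(g_0+h)-\de^*_{g_0+h}V=\Rc(g_0)+S+\mathcal R(S).
\]
The remainder $\mathcal R$ consists of terms bilinear in $g_0-\de$ and $(h,V)$, and of terms at least quadratic in $(h,V)$. For $r\le L$ these are $O(\eta\omega\|S\|)$ and
$O(r^2\|S\|^2)$ respectively. For $r\ge L$ only the second kind occurs, and it is $O(L^2\|S\|^2(L/r)^{2+2q})$.

Let $\chi=0$ for $r\le\frac34$ and $\chi=1$ for $r\ge1$. Since $\mu L^2\le\eta$, the map $S\mapsto-\chi(\Rc(g_0)+\mathcal R(S))$ is a contraction on a ball $\|S\|\le C\mu$. Its fixed
point gives a metric $g'=g_0+h$ with $\Rc(g')=\de^*_{g'}V$ for $r\ge1$. It is smooth by elliptic regularity.

\medskip\noindent{\bf Step 2.}
The Bianchi identity gives $\Delta_{g'}V+\Rc(V)=0$ for $r\ge1$. Hence $\Delta_\de V=O(\eta)r^{-2}|V|_2$. We know that $V=O(\mu)$ for $r\le2$. We also know that $V=O(r^{-1-q})$ at
infinity, with a constant depending on $L$. The Newton potential of an equivariant field has no monopole term. So it maps the weight $r^{-3-q}$ boundedly to the weight $r^{-1-q}$.
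Apply this to $V$, cut off near $r=1$, and absorb the $O(\eta)$ term. We get $V=O(\mu r^{-1-q})$ uniformly in $L$.

Now cut off $h$ on $C_{2,3}$. We obtain a metric $g''$, equal to $g$ for $r\le2$, with $\Rc(g'')=O(\mu r^{-2-q})$ and
\[
g''-\de=O(\eta)\big(r^{-1/2}+\min\{r/L,L/r\}^{1/2}\big).
\]

\medskip\noindent{\bf Step 3.}
Fill in $g''$ to a metric on $\R^4$ by cutting it off to $\de$ on $C_{1/2,3/4}$. The last weight is summable over dyadic radii. So a contraction argument with the Newton potential gives
equivariant harmonic coordinates $y=x+O(\eta r)$, with $y-x=O(r^{1/2})$ at infinity. In these coordinates the metric $\gamma$ satisfies
\begin{equation}\label{harm}
\gamma^{ab}\partial_a\partial_b\gamma=\gamma^{-1}*\gamma^{-1}*\partial\gamma*\partial\gamma-2\Rc(\gamma).
\end{equation}
We read this as a linear equation for $\gamma-\de$. The operator is an $O(\eta)$ perturbation of $\Delta_\de$, and the source is $O(\eta(1+r)^{-2-q})$. The operator is invertible for both
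decay rates $\frac12$ and $q$. Hence $\gamma-\de=O(\eta(1+r)^{-q})$. Interpolating between $x$ and $y$ on $C_{2,3}$ gives $\hat g$.

\medskip\noindent{\bf Proof of (b).}
Fill in both metrics in the same way, as in Step 3. It suffices to compare their values of $E$. Choose equivariant harmonic coordinates $y_j=x+O(\eta r^{1-q})$, and let $\gamma_1,\gamma_2$ be
the two metrics in these coordinates. This does not change $E$.

On the ball $B_{7/4}$, the map $\varphi=y_2\circ y_1^{-1}$ satisfies $\varphi^*\gamma_2=\gamma_1$ and $\varphi(0)=0$. Composing $y_2$ with a small rotation that commutes with $\Ga$, we may assume
that $d\varphi(0)$ is symmetric and positive. Let $\Theta$ be the $C^{2,1/2}$ norm of $\gamma_1-\gamma_2$ with weight $(1+r)^{-q}$. Then $|d\varphi(0)-{\rm Id}|\les\Theta$. The transformation law
for the Christoffel symbols, integrated along rays, gives
\[
\|\varphi-{\rm id}\|_{C^{3,1/2}(B_{7/4})}\les\Theta .
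\]
So $\Rc(\gamma_1)-\Rc(\gamma_2)=O(\eta\Theta)$ on $B_{3/2}$. For $r\ge1$ both Ricci tensors are $O(\mu r^{-2-q})$. Subtracting the two equations \eqref{harm} yields
$\Theta\les\eta\Theta+\mu$. Thus $\Theta\les\mu$.

Cut $\varphi$ off to a diffeomorphism $\tilde\varphi$ which equals $\varphi$ on $B_{5/4}$ and the identity outside $B_{3/2}$. Then $\tilde\varphi^*\gamma_2-\gamma_1$ vanishes on $B_{5/4}$ and is
$O(\mu r^{-q})$ in $C^2$ elsewhere. Along the segment joining these two metrics, $G=O(\mu r^{-2-q})$ for $r\ge5/4$. The first variation formula gives
\[
|E(\gamma_2)-E(\gamma_1)|\les\mu^2\int_1^\infty r^{1-2q}\,dr\les\mu^2 .
\]
This proves (b). \qed

\end{document}
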